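\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\wk}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Concentration and quantization for stationary solutions to the Keller--Segel system in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Steady states of the Keller--Segel model solve
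$$-\Delta u+\beta u=\rho\left(\frac{e^u}{\int_\Omega e^u}-\frac1{|\Omega|}\right)\ \text{ in }\Omega,\qquad \partial_{\mathbf n}u=0\ \text{ on }\partial\Omega .$$
We establish the concentration-compactness alternative for this problem on any smooth bounded domain of any dimension $N\ge3$. A sequence of solutions with mass and energy bounded from above is either compact in $H^1$, or it concentrates on a stationary varifold of codimension two with free boundary. The density of the limit is an integer multiple of $8\pi$ in the interior and of $4\pi$ on the boundary. In contrast with the planar case, quantization fails without the energy bound, on a whole interval of masses. We also prove, with no assumption on the energy, that all solutions of small mass are trivial.
\end{abstract}

\section{Introduction}

This paper deals with the Neumann problem
\begin{equation}\label{P}\tag{$P_{\beta,\rho}$}
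\begin{cases}
-\Delta u+\beta u=\rho\left(\dfrac{e^u}{\int_\Omega e^u}-\dfrac1{|\Omega|}\right)&\text{in }\Omega,\\[2mm]
\partial_{\mathbf n}u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
which describes the equilibria of the chemotaxis model of Keller and Segel \cite{KS}. Throughout, $N\ge3$ and $\Omega$ is a smooth bounded connected domain, either of $\R^N$ or of the product of $\R^2$ with a flat $(N-2)$-torus. The mass $\rho$ is positive, and $-\beta$ is not a positive Neumann eigenvalue of $-\Delta$. Unless we call them weak, solutions are classical, and they always have zero average. They are critical points of the energy
$$\cJ_{\beta,\rho}(u)=\frac12\int_\Omega\left(|\nabla u|^2+\beta u^2\right)-\rho\log\int_\Omega e^u .$$

In the plane, Battaglia \cite{Ba} obtained a general existence theorem for \eqref{P} by Morse theory. Like most of the planar theory, it rests on an alternative going back to \cite{BM,LS} and, for Neumann conditions, to \cite{SS,WW}. A sequence of solutions with bounded mass is either compact, or it concentrates at finitely many points, with mass $8\pi$ at interior points and $4\pi$ at boundary points. Recent developments, still in two dimensions, concern Palais--Smale sequences \cite{MMM} and degree formulas for systems \cite{HWZ}.

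For $N\ge3$ the problem is supercritical and much less is known. Agudelo and Pistoia \cite{AP} constructed, in symmetric domains, solutions which concentrate along $(N-2)$-dimensional minimal submanifolds of the boundary. Radial solutions, regular or singular, are studied for instance in \cite{PV,BCF,LZ}. For $-\Delta u=e^u$ there are partial regularity and blow-up results for stationary weak solutions in dimension three \cite{DL,DH} and for stable solutions \cite{Wa}. To our knowledge, no counterpart of the planar alternative was available. It was not known whether concentration has to occur in codimension two, whether the concentration set has to be minimal, or whether mass is quantized.

The closest results concern other equations. Critical points of the Ginzburg--Landau energy concentrate on stationary rectifiable varifolds of codimension two \cite{LR,BBO}, and we follow the general scheme of those works. Integer multiplicity holds for the Allen--Cahn \cite{HT} and abelian Higgs \cite{PS1} energies, which are carried by the core of the solution. It is false for the Ginzburg--Landau energy \cite{PS2}, which is spread over an unbounded number of scales.

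Our energy is also spread over many scales. The mass, on the other hand, sits at the smallest scale, where the limit profiles are not classified. We therefore work at an intermediate scale, chosen so that near most points the solution looks like a single flat filament. Let $m$ be its mass and $\tau$ its normalized Dirichlet energy, both per unit area. A transversal Poho\v zaev identity gives $m\le8\pi$, and a one-parameter family of monotonicity formulas gives $m(16\pi-\tau)\le8\pi\tau$. Together they imply $m\le\tau$, with equality only if $m=\tau=8\pi$. An upper bound on $\cJ_{\beta,\rho}$ gives the opposite inequality on average, and quantization follows.

Our main result reads as follows.

\begin{theorem}\label{main}
Let $u_k$ solve $(P_{\beta,\rho_k})$, with $\rho_k\to\rho>0$ and $\sup_k\cJ_{\beta,\rho_k}(u_k)<+\infty$. Along a subsequence, one of the following holds.

\emph{(Compactness)} $u_k$ converges to a weak solution of \eqref{P}, strongly in $H^1(\Omega)$ and in $C^1_{\rm loc}$ outside a closed $\cH^{N-2}$-negligible subset of $\overline\Omega$.

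\emph{(Concentration)} The set $\cS=\{x\in\overline\Omega:\ u_k(x_k)\to+\infty\text{ for some }x_k\to x\}$ is compact and $(N-2)$-rectifiable, with $0<\cH^{N-2}(\cS)<+\infty$, and
$$\rho_k\frac{e^{u_k}}{\int_\Omega e^{u_k}}\wk\mu=\Theta\,\cH^{N-2}\llcorner\cS,\qquad
\Theta\in\begin{cases}8\pi\N&\text{a.e. on }\cS\cap\Omega,\\4\pi\N&\text{a.e. on }\cS\cap\partial\Omega.\end{cases}$$
Moreover, $\mu$ is stationary with free boundary:
\begin{equation}\label{stat}
\int\dv_{\cS}X\,d\mu=0\qquad\text{for all }X\in C^1(\overline\Omega;\R^N)\text{ tangent to }\partial\Omega .
\end{equation}
Thus \emph{(Compactness)} holds whenever $\rho$ is not the total mass of such a measure.
\end{theorem}

For small masses no information on the energy is needed.

\begin{theorem}\label{small}
There is $\rho_0=\rho_0(\Omega,\beta)>0$ such that, for $\rho<\rho_0$, the only solution to \eqref{P} is $u\equiv0$.
\end{theorem}

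In general, however, the energy bound cannot be dropped. Set $\T=\R/2\pi\mathbb Z$ and let $B^2$ be the unit disk.

\begin{theorem}\label{counter}
Let $\Omega=B^2\times\T^{N-2}$. There is $m_0\in(0,8\pi)$ such that, for every $m\in(m_0,8\pi)$, problem \eqref{P} with $\rho=(2\pi)^{N-2}m$ has infinitely many solutions $u_k$, and
$$\rho\frac{e^{u_k}}{\int_\Omega e^{u_k}}\wk m\,\cH^{N-2}\llcorner\left(\{0\}\times\T^{N-2}\right).$$
\end{theorem}

\begin{remark}
Theorems \ref{main} and \ref{small} assume no symmetry, convexity or bound on the Morse index. If $N=3$, by \cite{AA} the set $\cS\cap\Omega$ is a locally finite network of straight segments. By Theorem \ref{main}, the energy of the solutions in Theorem \ref{counter} tends to $+\infty$. We do not describe all possible limits in that regime, nor do we determine which integer multiplicities actually occur in Theorem \ref{main}.
\end{remark}

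Section 2 contains the monotonicity formulas, the proof of Theorem \ref{small} and the compact case. Section 3 studies the solutions at the intermediate scale. Theorem \ref{main} is proved in Section 4 and Theorem \ref{counter} in Section 5.

We write $B(x,r)$ for metric balls, and $B_r$ for Euclidean balls centered at the origin. A \emph{plane} $P\subset\R^N$ always has dimension $N-2$. We set $\cH_P=\cH^{N-2}\llcorner P$ and denote by $\Pi_P$ the projection on the two directions orthogonal to $P$. Coordinates $(\xi,y)\in\R^2\times\R^{N-2}$ are \emph{adapted} to $P$ if they are orthonormal and $P=\{\xi=0\}$. The positive constants $c,C$ may change at each occurrence, and subsequences are not relabeled.

\section{Regularity issues}

In this section $u$ is a solution with $\rho\le\bar\rho$, and constants depend only on $\Omega,\beta,\bar\rho$. Set
$$L=\log\left(\frac1\rho\int_\Omega e^u\right),\qquad f=e^{u-L},\qquad \cE=1+\int_\Omega|\nabla u|^2,$$
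so that $\int_\Omega f=\rho$. Jensen's inequality, duality with the $L^\infty$ estimate for $-\Delta+\beta$, and interpolation give, in this order,
\begin{equation}\label{basic}
L\ge\log\frac{|\Omega|}\rho,\qquad \int_\Omega|u|\le C\rho,\qquad \int_\Omega u^2\le\e\int_\Omega|\nabla u|^2+C_\e\rho^2\quad\forall\,\e>0 .
\end{equation}
Our goal is to bound the energy at high levels of $u$ by the mass.

\begin{proposition}\label{tail}
There is $K\ge1$ such that, for every $t\ge K\cE$,
$$\int_{\{u>Kt\}}|\nabla u|^2\le Ct\int_{\{u>t\}}f .$$
\end{proposition}

To treat interior and boundary points together, we glue two copies of $\overline\Omega$ along the boundary, using the signed distance as a collar coordinate. This gives a smooth closed manifold $M$ with a Lipschitz metric $g$. The even extension of $u$ is of class $C^2$ and solves $-\Delta_gu=f-\beta u-\rho/|\Omega|$ weakly on $M$.

Composing a finite atlas with affine maps, we assign to each $x\in M$, in a Borel way, a chart $z$ centered at $x$ in which $g_{ij}(0)=\delta_{ij}$ and $|\partial g_{ij}|\le C$. The transition maps are uniformly bounded in $C^2$. After a harmless dilation of $\Omega$, we may assume that all charts are defined on $B_2$ and are $1.01$-bi-Lipschitz. In a chart, gradients and integrals are Euclidean.

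Set $T=\nabla u\otimes\nabla u-\left(\frac12|\nabla u|^2-f\right)\mathrm{Id}$. Let $\phi$ and $X$ be supported in $\overline{B_r}$. Testing the equation with $\phi$ and with $X\cdot\nabla u$, and using $f\nabla u=\nabla f$, we get
\begin{align}
\left|\int(\nabla u\cdot\nabla\phi-f\phi)\right|&\le C\int\big(r|\nabla u||\nabla\phi|+(rf+|u|+1)|\phi|\big),\label{weak}\\
\left|\int T:DX\right|&\le C\int(r|DX|+|X|)\left(|\nabla u|^2+f+u^2+1\right).\label{stress}
\end{align}

Let $\varphi(z)=\kappa(1-|z|^2)_+^3$ and $\psi(z)=6\kappa(1-|z|^2)_+^2$, with $\kappa$ such that $\int_{\R^N}\psi=1$. Then
\begin{equation}\label{weights}
\nabla\varphi=-z\psi,\qquad\psi^2\le C\varphi,\qquad\int\varphi\,d\cH_P\le\frac1{2\pi}\quad\text{for every plane }P.
\end{equation}
The last property holds because $\int_{\R^2}\psi(\xi,y)\,d\xi=2\pi\varphi(0,y)$. For $x\in M$, $s\ge0$ and $r=e^{-s}$ we define, in the chart at $x$,
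\begin{align*}
E(x,s)&=r^{2-N}\int\frac{|\nabla u|^2}2\varphi(z/r),&\theta(x,s)&=r^{2-N}\int f\varphi(z/r),\\
V(x,s)&=r^{-N}\int u\,\psi(z/r),&D(x,s)&=r^{-N}\int(z\cdot\nabla u)^2\psi(z/r),\\
Q(x,s)&=r^{2-N}\int_{B_r}\left(|\nabla u|^2+f+u^2+1\right),&h(x,s)&=L+2s-V(x,s).
\end{align*}
Errors will be measured by the decreasing function $\omega(s)=e^{-s}(\cE+s)$. A prime denotes $\partial_s$, and we omit $x$ when it is fixed.

The case $\gamma=2$ of the next lemma is a form of the known monotonicity formula for $-\Delta u=e^u$ (compare \cite{DL,DH}). The value relevant to quantization is $\gamma=4$.

\begin{lemma}\label{mono}
For all $x\in M$ and $s\ge0$,
\begin{equation}\label{growth}
Q(s)+\int_0^sD\le C(\cE+s),\qquad|V(s)|\le C+C\sqrt{s(\cE+s)},\qquad|V'-\theta|\le C\omega .
\end{equation}
Moreover, for all $\gamma\in\R$ and $\bar s\ge s$, with $C$ independent of $\gamma$,
\begin{equation}\label{key}
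\tfrac12E(\bar s)+2(\gamma-1)\big(V(\bar s)-V(s)\big)\le E(s)+\gamma^2(\bar s-s)+C(1+\omega(s)).
\end{equation}
\end{lemma}

\begin{proof}
We have $V'=-r^{-N}\int(z\cdot\nabla u)\psi(z/r)$, hence $V'^2\le\min\{D,CE\}$. Take $\phi=\varphi(z/r)$ in \eqref{weak} and $X=z\varphi(z/r)$ in \eqref{stress}. This yields
\begin{equation}\label{ode}
V'=\theta+O(r(1+Q)),\qquad(E-\theta)'=2\theta-D+O(rQ).
\end{equation}
In particular,
\begin{equation}\label{ode2}
\theta\le\tfrac12E+C+CrQ,\qquad(E-\theta)'=2V'-D+O(r(1+Q)).
\end{equation}
Since $2V'-D\le2-D/2$, integration gives
$$E(s)+\theta(s)+\int_0^sD\le C(\cE+s)+CrQ(s)+C\int_0^se^{-\sigma}Q(\sigma)\,d\sigma .$$
Let $Y(s)=\sup_{[0,s]}Q$. From $|V(0)|\le C$ and $V'^2\le CE$ we obtain $r^2V(s+1)^2\le C+CrY(s)$. By Poincar\'e's inequality,
\begin{align*}
Q(s+1)&\le C\left(E(s)+\theta(s)+1+r^2V(s+1)^2\right)\\
&\le C(\cE+s)+CrY(s)+C\int_0^se^{-\sigma}Q(\sigma)\,d\sigma .
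\end{align*}
Fix $s_1$ with $Ce^{-s_1}\le1/4$. On $[0,s_1+1]$ we trivially have $Q\le C\cE$. For $s\ge s_1$ it follows that $Y(s+1)\le C(\cE+s)+Y(s)/2$. Therefore $Y(s)\le C(\cE+s)$, which gives the first and third estimates in \eqref{growth}. The second follows from $V'^2\le D$.

Finally, by \eqref{ode2},
$$\big(E-\theta+2(\gamma-1)V-\gamma^2s\big)'\le-(V'-\gamma)^2+C\omega .$$
We integrate this and use the first inequality in \eqref{ode2} at $\bar s$ to get \eqref{key}.
\end{proof}

As a consequence, a ball whose energy is small compared with $h$ contains no concentration.

\begin{lemma}\label{clear}
There is $\eta>0$ such that, if $\Xi:=1+E(x,s)+\omega(s)\le\eta\,h(x,s)$, then
$$f\le Cr^{-2}\quad\text{in }B(x,r/10),\qquad u(x)\le V(x,s)+C\Xi .$$
\end{lemma}

\begin{proof}
Let $p\in B(x,r/8)$. By $V'^2\le CE$ and Poincar\'e's inequality,
$$E(p,s+3)+|V(p,s+3)-V(x,s)|\le C\Xi .$$
Hence \eqref{key} with $\gamma=2$ gives
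\begin{equation}\label{hlarge}
h(p,\bar s)\ge h(x,s)-C\Xi\qquad\forall\,\bar s\ge s+3 .
\end{equation}
Let $p$ maximize $(r/8-d(x,p))^2f(p)$ on this ball, and suppose that the maximum is at least $9$. Define $\bar s$ by $e^{2\bar s}=f(p)$. Then $\bar s\ge s+3$, and $f\le4f(p)$ on the ball of radius $e^{-\bar s}$ of the chart at $p$. Thus $\theta(p,\sigma)\le Ce^{2(\bar s-\sigma)}$ for $\sigma\ge\bar s$, and
$$h(p,\bar s)=u(p)-V(p,\bar s)=\int_{\bar s}^\infty V'(p,\sigma)\,d\sigma\le C\Xi .$$
This contradicts \eqref{hlarge} if $\eta$ is small. So the maximum is less than $9$, which gives the bound on $f$. Integrating $V'(x,\cdot)$ on $(s+3,\infty)$ now gives the bound on $u(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
Let $t\ge\cE$ and $s=K_1t$, and suppose that $V(x,s)\le4t$. By \eqref{key} with $\gamma=0$, applied between $0$ and $s$, we have $\Xi\le Ct$, with $C$ independent of $K_1$. Also $h(x,s)\ge(2K_1-4)t-C$. We fix $K_1$ so large that Lemma \ref{clear} applies, and obtain $u(x)\le Ct$.

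Now take $K$ large, $t\ge K\cE$, and a point with $u(x)>Kt$. By the above, $V(x,K_1t)>4t$. By \eqref{key} with $\gamma=2$, $V(x,t)\le2t+C\cE\le3t$. Hence $V'(x,\sigma)\ge1/K_1$ for some $\sigma\in[t,K_1t]$. Since $\omega(t)$ is small, $\theta(x,\sigma)\ge1/(2K_1)$. The set $\{u\le t\}$ contributes at most $Ce^{-2\sigma+t-L}\le Ce^{-t}$ to $\theta(x,\sigma)$. Setting $r_x=2e^{-\sigma}$ and using \eqref{growth}, we get
$$\int_{B(x,5r_x)}|\nabla u|^2\le Ct\,r_x^{N-2}\le Ct\int_{B(x,r_x)\cap\{u>t\}}f .$$
Vitali's covering lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $\bar\rho=1$ and $t=K\cE$. Testing the equation with $\min\{u,Kt\}$ gives
$$\int_{\{u\le Kt\}}|\nabla u|^2\le\rho Kt+|\beta|\int_\Omega u^2+C\rho^2 .$$
Together with Proposition \ref{tail} and \eqref{basic}, this yields $\cE-1\le C\rho\,\cE$. So $\cE\le2$ if $\rho$ is small.

Since $h(x,0)\ge\log(1/\rho)-C$, Lemma \ref{clear} applies at every point with $s=0$, and $u\le C$. Consequently $|e^u-1|\le C|u|$. As $\fint_\Omega e^u\ge1$, the right-hand side of \eqref{P} has $L^2$ norm at most $C\rho\|u\|_{L^2}$. Inverting $-\Delta+\beta$, we find $\|u\|_{L^2}\le C\rho\|u\|_{L^2}$, so $u\equiv0$ for small $\rho$.
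\end{proof}

\begin{corollary}\label{cpt}
Let $u_k$ solve $(P_{\beta,\rho_k})$ with $\rho_k\to\rho>0$. If $L_k$ and $\cE_k$ are bounded, then \emph{(Compactness)} holds along a subsequence.
\end{corollary}

\begin{proof}
We may assume that $L_k$ converges and that $u_k\to u$ weakly in $H^1$ and a.e. Testing with $(u_k-t)_+$ gives
\begin{equation}\label{trunc}
\int_\Omega f_k(u_k-t)_+=\int_{\{u_k>t\}}|\nabla u_k|^2+\int_\Omega\left(\beta u_k+\frac{\rho_k}{|\Omega|}\right)(u_k-t)_+ .
\end{equation}
In particular $\int f_k(u_k)_+\le C$. Let $t_j=2^jK\sup_k\cE_k$. Then $\sum_jt_j\int_{\{u_k>t_j\}}f_k\le C$, so for every $k$ and $J$ one of the first $J$ terms is at most $C/J$. Proposition \ref{tail} gives $\int_{\{u_k>Kt_J\}}|\nabla u_k|^2\le C/J$.

It follows that \eqref{trunc} tends to $0$ as $t\to\infty$, uniformly in $k$. So $f_k$ and $f_ku_k$ are equi-integrable, and they converge in $L^1$ to $f$ and $fu$. Thus $u$ is a weak solution. Testing its equation with truncations of $u$, and the equation for $u_k$ with $u_k$, we obtain $\int|\nabla u_k|^2\to\int|\nabla u|^2$.

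For $\cH^{N-2}$-a.e.\ $x$ we have $r^{2-N}\int_{B(x,r)}|\nabla u|^2\to0$ as $r\to0$. At such a point the limit satisfies $E(x,s)\to0$, hence $V(x,s)=o(s)$ and $h(x,s)\to\infty$. Therefore Lemma \ref{clear} applies to $u_k$, for some fixed $s$ and all large $k$. Elliptic estimates give $C^1$ convergence near $x$.
\end{proof}

\section{Analysis of filaments}

In this section we consider a sequence of solutions satisfying
\begin{equation}\label{regime}
\rho_k\le C,\qquad L_k\to+\infty,\qquad\cE_k\le CL_k ,
\end{equation}
and we mostly drop the index $k$. We set $Z=\{u\ge L/2\}\subset M$. Outside $Z$ we have $f\le e^{-L/2}$.

The \emph{blow-up} at $x\in M$ and scale $r=e^{-s}$ is defined, in the chart at $x$, by
$$U(z)=u(rz)-V(x,s),\qquad F(z)=r^2f(rz)=e^{U(z)-h},\qquad A=\frac{\nabla U\otimes\nabla U}L,$$
where $h=h(x,s)$. We will prove the following structure result.

\begin{proposition}\label{structure}
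Under \eqref{regime}, there are scales $r_k=e^{-s_k}\to0$ with $s_k=o(L_k)$, and sets $G_k\subset Z_k$ with $\int_{M\setminus G_k}f_k\to0$, having the following property. For any $x_k\in G_k$, every subsequence of the blow-ups at $(x_k,r_k)$ has a further subsequence along which
$$A\wk\tau\,\Pi_P\,\cH_P,\qquad F\wk m\,\cH_P$$
as measures on $\R^N$. Here $P$ is a plane through $0$, $\tau\in[c,C]$ is a constant, and $m$ is a function satisfying
\begin{equation}\label{gap}
0\le m\le\tau-c\,|\tau-8\pi|\qquad\text{a.e. on }P .
\end{equation}
\end{proposition}

After some preliminary bounds, we will estimate $m$ in two different ways. The scale will be chosen at the end.

\subsection{Density bounds and flat limits}

Let $R\ge1$ be fixed, with $Rr\le1$ and $s\le L$. By \eqref{growth} and Poincar\'e's inequality,
\begin{equation}\label{bdd}
\int_{B_R}|\nabla U|^2\le CR^{N-2}L,\qquad\int_{B_R}U^2\le C_RL .
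\end{equation}
In $B_R$ the equation becomes
\begin{equation}\label{resc}
-\dv(\mathsf a\nabla U)=\mathsf cF+w,\qquad|\mathsf a-\mathrm{Id}|+|\mathsf c-1|\le C_Rr,\qquad\|w\|_{L^2(B_R)}\le C_Rr\sqrt L,
\end{equation}
where $\mathsf c$ is the volume density. From now on, $T=\nabla U\otimes\nabla U-(\frac12|\nabla U|^2-F)\mathrm{Id}$. By \eqref{stress},
\begin{equation}\label{stress2}
\left|\int T:DX\right|\le C_R\,rL\,\|X\|_{C^1}\qquad\forall\,X\in C^1_c(B_R;\R^N).
\end{equation}

\begin{lemma}\label{dens}
There are $s_0\ge1$ and $\delta_0\in(0,1)$ such that, for $k$ large and $s_0\le s\le\delta_0L$,
$$\theta(x,s)\le C\quad\forall\,x\in M,\qquad E(x,s)\ge cL\quad\forall\,x\in Z .$$
\end{lemma}

\begin{proof}
If $\delta_0$ is small, \eqref{growth} gives $|V|\le L/4$ and $h\ge3L/4$. Let $\zeta\in C_c^\infty(B_2)$ be nonnegative and equal to $1$ on $B_1$. Testing \eqref{resc} with $\zeta U$ gives $\int\zeta\mathsf cFU\le CL$. Since $F(U-L/2)\ge-e^{L/2-h}\ge-1$, we get $\int\zeta F\le C$.

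Next, $\omega(s)\le Ce^{-s_0}L$. If $s_0$ is large and $E(x,s)<cL$ with $c$ small, Lemma \ref{clear} gives $u(x)\le L/4+C\Xi<L/2$. Thus $x\notin Z$.
\end{proof}

Consider blow-ups with $r\to0$ and $s\le\delta_0L/2$. Along a subsequence, $A\wk A_\infty$, and we set $\nu_\infty=\frac12\tr A_\infty$. We will often use the following consequence of Lemma \ref{dens}:
\begin{equation}\label{acc}
\text{if rescaled points of $Z$ converge to $z$, then }\nu_\infty\big(z+\overline{B_t}\big)\ge ct^{N-2}\quad\forall\,t>0 .
\end{equation}

\begin{lemma}\label{flat}
We have $\dv(A_\infty-\nu_\infty\mathrm{Id})=0$. If, in $B_R$, the measure $\nu_\infty$ is concentrated on a plane $P$, then $\nu_\infty=\tau\cH_P$ and $A_\infty=\tau\Pi_P\cH_P$ in $B_R$, for a constant $\tau$.
\end{lemma}

\begin{proof}
Divide \eqref{stress2} by $L$, noting that $F$ is bounded in $L^1_{\rm loc}$. This gives the first claim.

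In adapted coordinates, testing with $\xi_iY$ for an arbitrary field $Y$ gives $A_\infty e_i=\nu_\infty e_i$ for $i=1,2$. Since $A_\infty$ is nonnegative with trace $2\nu_\infty$, it equals $\Pi_P\nu_\infty$. The equation then says that $\nabla_y\nu_\infty=0$.
\end{proof}

\subsection{The mass of a single filament}

The next condition excludes clusters of several nearly parallel filaments. Let $0<\delta<\delta_0/4$, $R\ge2$ and $\Lambda>0$ be fixed.

\begin{definition}
A sequence of blow-ups at points $x\in Z$, with $s\in[\delta L,2\delta L]$, is called \emph{thin} if
\begin{equation}\label{thin}
\frac1L\iint_{\substack{z,z'\in B_R\\|z-z'|<t}}\big((z'-z)\cdot\nabla U(z')\big)^2|\nabla U(z)|^2\,dz\,dz'\le\Lambda t^{N-1}\qquad\forall\,t\in(0,2R].
\end{equation}
\end{definition}

At these scales $rL\to0$, so the errors in \eqref{resc} and \eqref{stress2} tend to zero. Unless otherwise stated, constants in this subsection may depend on the sequence.

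We use \eqref{thin} through a form of the best approximation estimate of Naber and Valtorta \cite{NV}. Given an open set $O\subset B_R$, let $\lambda_1\ge\lambda_2$ be the two largest eigenvalues of $\int_OA$. Let $P_O$ be the plane orthogonal to two corresponding eigenvectors and passing through the barycenter $\bar z$ of $|\nabla U|^2dz$ on $O$. Replacing $z'-z$ by $\bar z-z$ can only decrease the integral in $z$ below. Hence
\begin{equation}\label{nv}
\lambda_2\int_Od(z,P_O)^2|\nabla U|^2\le\frac1L\iint_{O\times O}\big((z'-z)\cdot\nabla U(z')\big)^2|\nabla U(z)|^2\,dz\,dz' .
\end{equation}

\begin{lemma}\label{plane}
Along a subsequence of a thin sequence, there are planes $P_k\to P\ni0$ such that
\begin{equation}\label{height}
\int_{B_R}d(z,P_k)^2|\nabla U|^2\le C .
\end{equation}
In $B_R$ we have $A\wk\tau\Pi_P\cH_P$ and $F\wk m\cH_P$, and $F\to0$ locally uniformly away from $P$. Moreover $c\le\tau\le C$ and $0\le m\le C$, with constants independent of $\delta,R,\Lambda$ and of the base points.
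\end{lemma}

\begin{proof}
Suppose that the matrix $A_\infty(B_R)$ has rank at most one. Then $A_\infty=2\nu_\infty\,v\otimes v$ in $B_R$, for a fixed unit vector $v$. By Lemma \ref{flat}, $(2v\otimes v-\mathrm{Id})\nabla\nu_\infty=0$, so $\nu_\infty$ is a multiple of Lebesgue measure. This contradicts \eqref{acc} at $z=0$.

Therefore $\lambda_2$ is bounded from below for $O=B_R$, and \eqref{height} follows from \eqref{nv} and \eqref{thin}. Dividing \eqref{height} by $L$, we see that $\nu_\infty$ is concentrated on a limit plane $P$, which contains $0$ by \eqref{acc}. Lemma \ref{flat} identifies $A_\infty$.

By \eqref{acc}, compact subsets of $B_R\setminus P$ eventually miss $Z$, so $F\to0$ uniformly on them. The bounds on $\tau$ and $m$ follow from \eqref{bdd} and Lemma \ref{dens}.
\end{proof}

We now use coordinates adapted to $P_k$. They differ from fixed coordinates adapted to $P$ by rigid motions tending to the identity. Estimate \eqref{height} says that the energy lies at distance of order $L^{-1/2}$ from $P_k$. In the spirit of Allard's harmonic approximation, we show that at this order it lies on a single harmonic graph.

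\begin{lemma}\label{graph}
Along a further subsequence, there is a harmonic function $b:P\cap B_R\to\R^2$ such that, for every compact $K\subset P\cap B_R$ and all small $t>0$,
\begin{equation}\label{variance}
\limsup_{k\to\infty}\int_{\{|\xi|<t,\ y\in K\}}\left|\xi-\frac{b(y)}{\sqrt L}\right|^2|\nabla U|^2\le Ct .
\end{equation}
\end{lemma}

\begin{proof}
We know that $|\nabla U|^2/L\wk2\tau\cH_P$. By \eqref{height} and the Cauchy--Schwarz inequality, we may assume
$$L^{-1/2}\,\xi\,|\nabla U|^2\wk2\tau\,b\,\cH_P\qquad\text{for some }b\in L^2(P\cap B_R;\R^2).$$
For $\Psi\in C_c^\infty(B_R)$, take $X=(\nabla_\xi\Psi,-\nabla_y\Psi)$ in \eqref{stress2}. The mixed terms cancel because $T$ is symmetric, so
\begin{equation}\label{wave}
\int T_{\xi\xi}:\nabla^2_\xi\Psi=\int T_{yy}:\nabla_y^2\Psi+o(1).
\end{equation}
Choose $\Psi=\chi(\xi)\,\xi_i\,\phi(y)$, where $\chi=1$ near $0$. The left-hand side is bounded, by \eqref{height}. Since $|\nabla_yU|^2/L\to0$ in $L^1_{\rm loc}(B_R)$, on the support of $\Psi$ we have
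$$L^{-1/2}\int|\xi|\left(|\nabla_yU|^2+F\right)\le C\left(\frac1L\int|\nabla_yU|^2\right)^{1/2}+CL^{-1/2}\to0 .$$
Dividing \eqref{wave} by $\sqrt L$, we obtain $\int b_i\Delta\phi=0$. So $b$ is harmonic.

Fix $t$ and pass to a subsequence realizing the upper limit in \eqref{variance}. Cover $K$ by cubes $q\subset P$ from a grid of side $t$, and let $O_q=\{|\xi|<t\}\times q$. We have $\int_{O_q}A\to\tau t^{N-2}\Pi_P$. Hence, for $k$ large, $P_{O_q}$ is the graph of an affine function $a_q(y)$ of slope at most $1$. By \eqref{nv} and \eqref{thin}, the numbers
$$\e_q=\int_{O_q}|\xi-a_q(y)|^2|\nabla U|^2\qquad\text{satisfy}\qquad\sum_q\e_q\le Ct^{2-N}t^{N-1}=Ct .$$
Comparing with \eqref{height} gives $\int_{O_q}|\sqrt La_q|^2|\nabla U|^2/L\le C$. So the affine functions $\sqrt La_q$ are bounded. We may assume that $\sqrt La_q\to\bar a_q$ and $\e_q\to\bar\e_q$. For $\phi\in C_c(q;\R^2)$,
$$2\tau\int_q(b-\bar a_q)\cdot\phi=\lim L^{-1/2}\int_{O_q}(\xi-a_q)\cdot\phi\,|\nabla U|^2\le\left(2\tau\bar\e_q\int_q|\phi|^2\right)^{1/2}.$$
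Thus $2\tau\int_q|b-\bar a_q|^2\le\bar\e_q$. By the triangle inequality,
$$\limsup_{k\to\infty}\int_{O_q}|\xi-b/\sqrt L|^2|\nabla U|^2\le4\bar\e_q .$$
Summing over $q$ proves \eqref{variance}.
\end{proof}

\begin{lemma}\label{upper}
For a thin sequence, $m\le8\pi$ a.e.\ on $P\cap B_R$.
\end{lemma}

\begin{proof}
We first find the limit of $\nabla U$ away from $P$. Let $\Gamma$ be the fundamental solution of $-\Delta$ in $\R^N$. By \eqref{resc}, $-\Delta U-\mathsf cF\to0$ in $H^{-1}(B_R)$. Hence
$$U=\Gamma*(\mathsf cF\mathbf 1_{B_R})+H+o(1)\qquad\text{in }H^1(B_R),$$
with $H$ harmonic. The gradient of the first term is bounded in $L^1(B_R)$, so \eqref{height} gives $\int_{B_R}|\xi||\nabla H|\le C$.

This bounds $\nabla H$ locally. Indeed, use the mean value property on a ball $z+B_t\subset B_R$, splitting the ball at $|\xi|=\e t$:
$$|\nabla H(z)|\le C\e^2\sup_{z+B_t}|\nabla H|+C\e^{-1}t^{-N-1}.$$
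For $R'<R$, it suffices to apply this at a maximum point of $(R'-|z|)^{N+1}|\nabla H|$ in $B_{R'}$, with $t=(R'-|z|)/2$ and $\e$ small.

It follows that, along a subsequence, $\nabla U\to\nabla U_\infty$ in $L^2_{\rm loc}(B_R\setminus P)$, where $U_\infty-\Gamma*(m\mathbf 1_{B_R}\cH_P)$ is harmonic in $B_R$. For $\xi\ne0$, the function $\nabla\Gamma(\xi,\cdot)$ is integrable on $\R^{N-2}$, with integral $-(\xi,0)/(2\pi|\xi|^2)$. Since $m$ is bounded,
\begin{equation}\label{field}
\e\nabla U_\infty(\e\xi,y)\to-\frac{m(y)}{2\pi}\frac{(\xi,0)}{|\xi|^2}\qquad\text{as }\e\to0,
\end{equation}
in $L^2$ on $\{1\le|\xi|\le2\}$, locally in $y$.

Now fix a Lebesgue point $y_0\in P\cap B_R$ of $m$, and let $a$ be the first order Taylor polynomial of $b$ at $y_0$. We apply \eqref{wave} in coordinates adapted to the tilted plane $\{\xi=a(y)/\sqrt L\}$. The change of coordinates tends to the identity, so it does not affect $m$ or $U_\infty$. Take
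$$\Psi=\e^2\chi(|\xi|/\e)\,\phi(y),\qquad\phi(y)=\phi_0\left(\frac{y-y_0}t\right).$$
Here $\phi_0\ge0$ is a nonzero test function on the unit ball, and $\chi$ is smooth, with $\chi(\sigma)=\sigma^2/2$ for $\sigma\le1$ and $\chi(\sigma)=0$ for $\sigma\ge2$. We let first $k\to\infty$ and then $\e\to0$.

On $\{|\xi|<\e\}$, the integrand on the left-hand side of \eqref{wave} is
$$\phi\tr T_{\xi\xi}=\phi\left(2F-|\nabla_yU|^2\right)\le2\phi F .$$
So this region contributes at most $2\int m\phi$. By \eqref{field}, the contribution of $\{\e<|\xi|<2\e\}$ tends to
$$\int\phi(y)\int_1^2\frac{m(y)^2}{8\pi^2\sigma^2}\left(\chi''(\sigma)-\frac{\chi'(\sigma)}\sigma\right)2\pi\sigma\,d\sigma\,dy=-\int\frac{m^2}{4\pi}\phi .$$
On the right-hand side, $|\nabla_y^2\Psi|$ is at most $Ct^{-2}$ times the squared distance from the tilted plane. The term containing $F$ vanishes in the limit. By \eqref{variance}, the remaining terms are bounded in the limit by
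$$Ct^{-2}\int_{\{|y-y_0|<t\}}|b-a|^2\,dy\le Ct^N .$$
We conclude that
$$\int\left(\frac{m^2}{4\pi}-2m\right)\phi\,dy\le Ct^N .$$
Dividing by $t^{N-2}$ and letting $t\to0$ gives $m(y_0)\le8\pi$.
\end{proof}

\subsection{The energy of a single filament}

The second estimate says that a filament with little energy must carry its mass at very high values of $U$, which in turn costs energy.

\begin{lemma}\label{lower}
For a thin sequence, $m(16\pi-\tau)\le8\pi\tau+C\sqrt\delta$ a.e.\ on $P\cap B_R$. The constant is independent of $\delta,R,\Lambda$ and of the base points.
\end{lemma}

\begin{proof}
Fix a compact set $K\subset B_R$, and $\sigma_0>0$ with $2e^{-\sigma_0}<d(K,\partial B_R)$. For $z\in K$, let $p\in M$ be the point with coordinate $rz$, and set $\widetilde V(z,\sigma)=V(p,s+\sigma)-V(x,s)$. By \eqref{weights}, \eqref{bdd} and Lemma \ref{plane}, uniformly on $K$,
$$E(p,s+\sigma_0)\le\frac{\tau L}{2\pi}+o(L),\qquad\widetilde V(z,\sigma_0)=o(L).$$
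Hence \eqref{key} with $\gamma=4$ gives
\begin{equation}\label{four}
6\widetilde V(z,\sigma)\le\frac{\tau L}{2\pi}+16\sigma+o(L)\qquad\forall\,z\in K,\ \sigma\ge\sigma_0 .
\end{equation}
Since $\widetilde V(z,\sigma)$ is an average of $U$ at scale $e^{-\sigma}$, Poincar\'e's inequality also gives
\begin{equation}\label{poinc}
\int_K\big(U-\widetilde V(\cdot,\sigma)\big)^2\le C_RLe^{-2\sigma}.
\end{equation}

Let $\e>0$ and $t_*=4h-\frac{\tau L}{4\pi}-10\e L$. For an integer $j\in[h-\e L-1,t_*]$, define $\sigma$ by $2\sigma=j-h+2\e L$. Then \eqref{four} yields
$$6\widetilde V(z,\sigma)\le6j+2(j-t_*)-4\e L+o(L)\le6(j-1).$$
By \eqref{poinc}, the set $K\cap\{U\ge j\}$ has measure at most $C_RLe^{-2\sigma}$. Therefore
$$\int_{K\cap\{j\le U<j+1\}}F\le C_RLe^{j-h-2\sigma}=C_RLe^{-2\e L}.$$
There are $O(L)$ such integers, and $F\le e^{-\e L}$ where $U\le h-\e L$. Hence $\int_{K\cap\{U\le t_*\}}F\to0$.

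Test \eqref{resc} with $\zeta U/L$, where $\zeta\in C_c^\infty(B_R)$ is nonnegative. The functions $U/\sqrt L$ are bounded in $H^1(B_R)$, their gradients tend to zero away from $P$, and $\int U\psi=0$. So they tend to zero in $L^2(B_R)$, and the term containing $\nabla\zeta$ disappears in the limit. Since $FU\ge t_*F\mathbf 1_{\{U>t_*\}}-e^{-h}$, we obtain
$$2\tau\int\zeta\,d\cH_P=\lim\frac1L\int\zeta\mathsf cFU\ge\left(\liminf\frac{t_*}L\right)\int\zeta m\,d\cH_P .$$
By \eqref{growth}, $\liminf h/L\ge1-C\sqrt\delta$. Letting $\e\to0$, we get $2\tau\ge m\left(4-\frac\tau{4\pi}-C\sqrt\delta\right)$, which is the claim.
\end{proof}

It remains to find a scale at which most blow-ups are thin.

\begin{proof}[Proof of Proposition \ref{structure}]
Fix a large integer $j$, and take $\delta=1/j$ and $R=j$. Set
$$\widehat D(p,s)=\int_{-\log(8R)}^\infty e^{-\sigma}D(p,s+\sigma)\,d\sigma .$$
By \eqref{growth}, $\int_{\delta L}^{2\delta L}\widehat D(p,s)\,ds\le C_jL$ for every $p$. So there is $s\in[\delta L,2\delta L]$ such that $\int_M\widehat D(\cdot,s)|\nabla u|^2\le C_jL$. With $r=e^{-s}$, define
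$$I(x)=\frac{r^{2-N}}L\int_{B(x,2Rr)}\widehat D(\cdot,s)|\nabla u|^2 .$$
Fubini's theorem and the mass bound in Lemma \ref{dens} give $\int_MIf\le C_j$. For $k$ large, the set $G_{k,j}=Z\cap\{I\le jC_j\}$ therefore satisfies $\int_{M\setminus G_{k,j}}f\le2/j$.

We claim that blow-ups at points $x\in G_{k,j}$ and scale $r$ are thin. Let $z\in B_R$ correspond to $p\in M$. In the rescaled chart at $x$, the radial vector field of the chart at $p$ equals $z'-z+O(r|z'-z|^2)$. Hence, for $t\le2R$, $e^{-\sigma}\in[2t,4t]$ and $k$ large,
$$t^{-N}\int_{\{|z'-z|<t\}}\big((z'-z)\cdot\nabla U(z')\big)^2dz'\le CD(p,s+\sigma)+Cr^2t^2Q(p,s+\sigma).$$
The last term is at most $1$, by \eqref{growth}. Averaging in $\sigma$, the left-hand side is at most $C\widehat D(p,s)/t+1$. Integrating against $|\nabla U(z)|^2/L$ proves \eqref{thin}, with $\Lambda$ depending only on $j$.

Let $\mathcal K$ be the set of pairs $(\tau\Pi_P\cH_P,m\cH_P)$, where $P\ni0$, $\tau$ is in the range of Lemma \ref{plane}, and
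\begin{equation}\label{two}
0\le m\le8\pi,\qquad m(16\pi-\tau)\le8\pi\tau .
\end{equation}
By \eqref{bdd} and Lemma \ref{dens}, all the measures involved satisfy uniform local bounds. We metrize their local weak convergence, and $\mathcal K$ is then compact. Lemmas \ref{plane}, \ref{upper} and \ref{lower} show that
$$\lim_{j\to\infty}\ \limsup_{k\to\infty}\ \sup_{x\in G_{k,j}}\operatorname{dist}\big((A,F),\mathcal K\big)=0 .$$
We take $G_k=G_{k,j(k)}$, with the corresponding scale, where $j(k)\to\infty$ slowly enough.

Finally, \eqref{two} implies \eqref{gap}. If $\tau\ge8\pi$, the first inequality gives $\tau-m\ge\tau-8\pi$. If $\tau<8\pi$, the second gives
$$\tau-m\ge\frac{\tau(8\pi-\tau)}{16\pi-\tau}\ge c\,(8\pi-\tau).\qedhere$$
\end{proof}

\section{Proof of the main result}

We need two classical tools from geometric measure theory.

\begin{lemma}[Preiss \cite{Pr}]\label{preiss}
Let $\mu$ be a Radon measure on $\R^N$, and let $d$ be an integer. If $\lim_{r\to0}r^{-d}\mu(B(x,r))$ exists in $(0,\infty)$ for $\mu$-a.e.\ $x$, then $\mu$ is $d$-rectifiable.
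\end{lemma}

\begin{lemma}[Allard's strong constancy lemma \cite{Al}]\label{allard}
Let $B\subset\R^d$ be a ball, and let $W_k\ge0$ be bounded in $L^1(B)$. Assume that $|\int W_k\dv Y|\le\e_k\|Y\|_{C^1}$ for all $Y\in C^1_c(B;\R^d)$, with $\e_k\to0$. Then a subsequence converges in $L^1_{\rm loc}(B)$ to a constant.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\log\int_\Omega e^{u_k}=L_k+\log\rho_k$. So the energy bound and \eqref{basic} give
\begin{equation}\label{budget}
\frac12\int_\Omega|\nabla u_k|^2\le(1+\e)\rho_kL_k+C_\e\qquad\forall\,\e>0 .
\end{equation}
If $L_k$ has a bounded subsequence, Corollary \ref{cpt} gives (Compactness). Otherwise \eqref{regime} holds. We may then assume that, on $M$,
$$\mu_k:=f_k\,dx\wk\widehat\mu,\qquad\nu_k:=\frac{|\nabla u_k|^2}{2L_k}\,dx\wk\widehat\nu .$$
By \eqref{budget}, $\widehat\nu(M)\le2\rho=\widehat\mu(M)$. The limit $\mu$ of $f_k$ on $\overline\Omega$ agrees with $\widehat\mu$ in $\Omega$ and with $\widehat\mu/2$ on $\partial\Omega$.

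\medskip\noindent\emph{Step 1: $\widehat\nu=\widehat\mu$, and most filaments have energy $8\pi$.}
Take $r=r_k$ and $G_k$ from Proposition \ref{structure}. Let $\{x_i\}$ be a maximal $r$-separated subset of $G_k$. By Lemma \ref{dens}, it has at most $Cr^{2-N}$ points. Uniformly in $i$, the blow-up at $x_i$ is within distance $o(1)$ of a limit as in Proposition \ref{structure}, with parameters $(P_i,\tau_i,m_i)$. Set
$$\widetilde\zeta_i=\min\left\{1,\left(2-\frac{d(\cdot,x_i)}r\right)_+\right\},\qquad\zeta_i=\frac{\widetilde\zeta_i}{\max\{1,\sum_l\widetilde\zeta_l\}} .$$
Then $\sum_i\zeta_i\le1$, with equality on $G_k$. Also $|\nabla\zeta_i|\le C/r$, and $\zeta_i\ge c$ on $B(x_i,r)$. By \eqref{gap},
$$\int\zeta_i\,d(\nu_k-\mu_k)\ge r^{N-2}\big(c|\tau_i-8\pi|-o(1)\big).$$
Multiply by $\phi(x_i)$, where $\phi\ge0$ is continuous, and sum over $i$. Since $\mu_k(M\setminus G_k)\to0$, we obtain $\widehat\nu\ge\widehat\mu$. Comparing total masses, $\widehat\nu=\widehat\mu$. The same sum with $\phi=1$ now shows that
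\begin{equation}\label{defect}
\e_k:=\int\Big(1-\sum_i\zeta_i\Big)d\nu_k+r^{N-2}\sum_i|\tau_i-8\pi|\to0 .
\end{equation}

\medskip\noindent\emph{Step 2: rectifiability.}
Since $\mu_k(M\setminus Z_k)\to0$, every point of $\operatorname{spt}\widehat\mu$ is a limit of points of $Z_k$. Conversely, by Lemma \ref{dens} and \eqref{growth}, every limit $p$ of points of $Z_k$, along any subsequence, satisfies
$$ct^{N-2}\le\widehat\nu(B(p,t))\le Ct^{N-2}\qquad\text{for small }t.$$
So $f_k\to0$ locally uniformly outside $\operatorname{spt}\widehat\mu$. There $u_k$ is locally bounded, by \eqref{basic} and elliptic estimates. It follows that $\cS=\operatorname{spt}\mu$, and that $\mu$ is comparable to $\cH^{N-2}\llcorner\cS$.

Divide \eqref{stress} by $L_k$ and pass to the limit, with $X=z\chi(|z|/t)$. Here $\chi\ge0$ is any smooth nonincreasing function which is constant near $0$ and vanishes on $[1,\infty)$. The function $J(t)=\int\chi(|z|/t)\,d\widehat\nu$ satisfies
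$$tJ'(t)-(N-2)J(t)\ge-Ct\big(J(t)+tJ'(t)\big),$$
with $C$ independent of $\chi$. Hence $e^{Ct}t^{2-N}\widehat\nu(\{|z|<t\})$ is nondecreasing for small $t$. Thus the $(N-2)$-density of $\widehat\mu$, and that of $\mu$, exists at every point. By Lemma \ref{preiss}, both measures are rectifiable.

\medskip\noindent\emph{Step 3: quantization.}
At $\widehat\mu$-a.e.\ point $p$, the rescalings of $\widehat\mu=\widehat\nu$ converge to $\widehat\Theta\cH_P$, for some plane $P$ and some $\widehat\Theta>0$. We must show that $\widehat\Theta\in8\pi\N$.

Choose $R_k\to0$ so slowly that $\varrho:=r_k/R_k\to0$, that $\e_kR_k^{2-N}\to0$, and that the blow-ups at $(p,R_k)$ satisfy $|\nabla U|^2/(2L)\wk\widehat\Theta\cH_P$. We work in these rescaled coordinates, adapted to $P$, and call $|\nabla U|^2/(2L)$ the energy. By Lemma \ref{flat},
\begin{equation}\label{tilt}
|\nabla_yU|^2/L\to0\qquad\text{in }L^1_{\rm loc}(\R^N).
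\end{equation}
Let $\chi(\xi)$ be a cutoff equal to $1$ near $0$, and set
$$W_k(y)=\int_{\R^2}\chi(\xi)\frac{|\nabla U|^2}{2L}\,d\xi .$$
Take $X=(0,\chi(\xi)Y(y))$ in \eqref{stress2} and use \eqref{tilt}. We get $|\int W_k\dv Y|\le o(1)\|Y\|_{C^1}$. By Lemma \ref{allard}, $W_k\to\widehat\Theta$ in $L^1_{\rm loc}$.

Consider the points $x_i=(\xi_i,y_i)$ lying in a large fixed ball. There are $O(\varrho^{2-N})$ of them, by Lemma \ref{dens}, and $\max_i|\xi_i|\to0$, by \eqref{acc}. At these scales the changes of chart tend to rigid motions, so we may regard the $P_i$ as linear subspaces in the present coordinates. We have
$$\frac1L\int_{x_i+B_{\varrho/3}}|\nabla_yU|^2\ge\varrho^{N-2}\left(c|\Pi_{P_i}-\Pi_P|^2-o(1)\right).$$
Together with \eqref{defect} and \eqref{tilt}, this gives numbers $\e_k'\to0$ such that
$$|\tau_i-8\pi|+|\Pi_{P_i}-\Pi_P|\le\e_k'$$
for all but $o(\varrho^{2-N})$ of these indices. For the indices satisfying this inequality, we call the ball $x_i+B_{3\varrho}$ \emph{good}. By \eqref{defect} and \eqref{bdd}, the energy in $\operatorname{spt}\chi\times[0,1]^{N-2}$ outside the good balls tends to zero.

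Averaging over a grid of side $\varrho$, we find cubes $q=q_k\subset[0,1]^{N-2}$ with two properties. First, $\fint_qW_k\to\widehat\Theta$. Second, the energy in the column $\operatorname{spt}\chi\times q$ outside the good balls is $o(|q|)$.

Among the good balls meeting this column, choose a maximal family with $|\xi_i-\xi_l|\ge\varrho$ for $i\ne l$. Let $n_k$ be its cardinality. The blow-up at $(x_i,r_k)$ has energy converging to $8\pi\cH_P$. By \eqref{acc}, the points of $Z$ within distance $C\varrho$ of $x_i$ are therefore within distance $o(\varrho)$ of $x_i+P$. Since $|y_i-y_l|\le C\varrho$, the family must satisfy $|\xi_i-\xi_l|>10\varrho$ for $k$ large.

So the $n_k$ boxes $\{|\xi-\xi_i|<5\varrho\}\times q$ are disjoint, and $\chi=1$ on them. They cover the part of the column lying in good balls, and each has energy $(8\pi+o(1))|q|$. Hence
$$(8\pi+o(1))\,n_k\to\widehat\Theta,$$
and $\widehat\Theta\in8\pi\N$. The density of $\mu$ is $\widehat\Theta$ in $\Omega$ and $\widehat\Theta/2$ on $\partial\Omega$, as claimed.

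\medskip\noindent\emph{Step 4: stationarity.}
By Step 1, on $\overline\Omega$ we may assume that $\nabla u_k\otimes\nabla u_k/L_k\wk\mathsf B\mu$, where $\mathsf B$ is symmetric and nonnegative, with trace $2$. Let $X$ be tangent to $\partial\Omega$, and multiply the equation by $X\cdot\nabla u_k/L_k$. No boundary terms appear, and $\int_\Omega u_k^2=o(L_k)$ by \eqref{basic}. In the limit,
\begin{equation}\label{B}
\int(\mathrm{Id}-\mathsf B):DX\,d\mu=0 .
\end{equation}
At Lebesgue points of $\mathsf B$, the blow-up of Step 3 and Lemma \ref{flat} show that $\mathsf B=\Pi_{T_p\cS}$ for $\mu$-a.e.\ $p\in\Omega$. For $\mu$-a.e.\ $p\in\partial\Omega$, they show that $\mathsf B$ vanishes on $T_p\cS\subset T_p\partial\Omega$.

Let $d$ be the distance from $\partial\Omega$. In \eqref{B} take $X=d\,\chi(d/\e)Y$, with $\chi$ a cutoff and $Y$ arbitrary, and let $\e\to0$. This gives $\mathsf B\mathbf n=\mathbf n$ at $\mu$-a.e.\ boundary point. Since $\tr\mathsf B=2$, we have $\mathsf B=\Pi_{T_p\cS}$ there too. Thus \eqref{B} is \eqref{stat}.
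\end{proof}

\begin{remark}
When $L_k\to\infty$, the proof only uses $\cJ_{\beta,\rho_k}(u_k)\le o(L_k)$. Step 1 also shows that every sequence of solutions with $\rho_k\to\rho>0$ and $L_k\to\infty$ satisfies $\liminf\cJ_{\beta,\rho_k}(u_k)/L_k\ge0$.
\end{remark}

\section{Failure of quantization}

The solutions in Theorem \ref{counter} are modeled on filaments which oscillate periodically along their axis. These bifurcate from the planar Liouville bubble, by the mechanism used by Dancer \cite{Da} for other semilinear equations. Periodic isothermal filaments have also been computed numerically in astrophysics \cite{Cu}.

\begin{proof}[Proof of Theorem \ref{counter}]
Let $F_0=8(1+|\xi|^2)^{-2}$. The operator $-\Delta-F_0$ on $L^2(\R^2)$ has a lowest eigenvalue $-\alpha_0^2<0$, which is simple, with a radial eigenfunction $\phi_0$.

Let $\mathcal X$ and $\mathcal Y$ be the spaces of continuous functions on $\R^2\times\T$, radial in $\xi$ and even in $y$, with finite norms
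$$\|F\|_{\mathcal X}=\sup\,(1+|\xi|)^3|F|,\qquad\|U\|_{\mathcal Y}=\sup\frac{|U|}{\log(2+|\xi|)} .$$
A bar denotes the average in $y$. For $\alpha$ near $\alpha_0$, define $K_{0,\alpha}:\mathcal X\to\mathcal Y$ by
$$K_{0,\alpha}F=-\int_0^{|\xi|}\log\frac{|\xi|}t\,\overline F(t)\,t\,dt+\left(-\Delta_\xi-\alpha^2\partial_y^2\right)^{-1}\left(F-\overline F\right).$$
On functions with zero $y$-average, the inverse operator has an exponentially decaying kernel. So the second term and its gradient are $O(|\xi|^{-3})$.

For small $\e>0$, let $U$ be the zero-average solution of the Neumann problem
$$\left(-\Delta_\xi-\alpha^2\partial_y^2+\beta\e^2\right)U=F-\fint F\qquad\text{in }\{|\xi|<1/\e\}\times\T .$$
On this set, define $K_{\e,\alpha}F=U-\overline U(0)$. Extend it by requiring $K_{\e,\alpha}F-K_{0,\alpha}F$ to be independent of $|\xi|$ for $|\xi|\ge1/\e$. We claim that
\begin{equation}\label{Keps}
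|K_{\e,\alpha}F-K_{0,\alpha}F|\le C\|F\|_{\mathcal X}\min\{1,\e(1+|\xi|)\}.
\end{equation}
To see this, let $\|F\|_{\mathcal X}=1$. In the variable $\e\xi$, the function $\overline U$ solves a Neumann problem on $B^2$ with data bounded in $L^1$, so it is bounded in $L^3(B^2)$. The average of the difference in \eqref{Keps} is therefore a radial function, vanishing at $0$, with Laplacian bounded in $L^3(B^2)$. Hence it is $O(\e|\xi|)$. The remaining part solves a uniformly coercive problem, with right-hand side $O(\e^2(1+|\xi|)^{-3})$ and Neumann data $O(\e^3)$. It is $O(\e^2)$ in $H^1$ and, by local estimates, in $L^\infty$. This proves \eqref{Keps}.

The argument also works for complex $\alpha$ near $\alpha_0$, so \eqref{Keps} holds for the $\alpha$-derivatives too. Consequently $K_{\e,\alpha}$ and $\partial_\alpha K_{\e,\alpha}$ are continuous in the norm of $\mathcal L(\mathcal X,\mathcal Y)$ at $\e=0$. For $\e>0$, continuity follows from elliptic estimates. Since $8e^{K_{0,\alpha}F_0}=F_0$ decays like $|\xi|^{-4}$, the map
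$$\mathcal G_\e(\alpha,F)=F-8e^{K_{\e,\alpha}F}$$
takes a neighborhood of $(\alpha_0,F_0)$ smoothly into $\mathcal X$. It depends continuously on small $\e\ge0$, together with its derivatives.

The linearization $\mathcal A=\mathrm{Id}-F_0K_{0,\alpha_0}$ is a compact perturbation of the identity. If $\mathcal AF=0$, then $U=K_{0,\alpha_0}F$ solves $-\Delta_\xi U-\alpha_0^2U_{yy}=F_0U$. Its average vanishes at $\xi=0$, hence everywhere. Its Fourier modes of order at least two vanish by the choice of $\alpha_0$. So $\ker\mathcal A$ is spanned by $\Phi=F_0\phi_0\cos y$, and the range of $\mathcal A$ consists of the functions orthogonal to $\phi_0\cos y$. The transversality condition holds, because
$$\int\left(F_0\,\partial_\alpha K_{0,\alpha_0}\Phi\right)\phi_0\cos y=-2\alpha_0\int\phi_0^2\cos^2y\ne0 .$$

Since $\mathcal A$ is invertible on functions independent of $y$, the function $F_0$ continues to $y$-independent zeros $F_\e$ of $\mathcal G_\e$. They do not depend on $\alpha$. As in the theorem of Crandall and Rabinowitz \cite{CR}, we apply the implicit function theorem to
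$$t^{-1}\mathcal G_\e\big(\alpha,F_\e+t(\Phi+\Psi)\big)=0,$$
with unknowns $\alpha$ and $\Psi$, the latter in a complement of $\Phi$. We obtain zeros $(\alpha(t,\e),F(t,\e))$ of $\mathcal G_\e$, continuous on $[0,t_0]\times[0,\e_0]$, with $0<\alpha<2\alpha_0$. For $t>0$, the function $F(t,\e)$ depends on $y$.

The mass $m(t,\e)=\int_{\{|\xi|<1/\e\}}\overline{F(t,\e)}$ is continuous, and $m(0,0)=8\pi$. For $\e=0$, the function $U=K_{0,\alpha}F$ solves $-\Delta_\xi U-\alpha^2U_{yy}=8e^U$, and
$$\nabla U=-\frac m{2\pi}\frac{(\xi,0)}{|\xi|^2}+O(|\xi|^{-2}).$$
Multiplying the equation by $\xi\cdot\nabla_\xi U$ gives
$$2m-\frac{m^2}{4\pi}=\alpha^2\fint_{\T}\int_{\R^2}U_y^2 .$$
Therefore $m_0:=m(t_0,0)<8\pi$.

Fix $m\in(m_0,8\pi)$ and a large integer $k$. The Poincar\'e--Miranda theorem on $[0,t_0]\times[0,2\alpha_0/k]$ gives a point where
$$m(t,\e)=m,\qquad\alpha(t,\e)=k\e .$$
In particular $\e>0$. Up to an additive constant, $u_k(\xi,y)=(K_{\e,\alpha}F)(\xi/\e,ky_1)$ solves \eqref{P} with $\rho=(2\pi)^{N-2}m$. Its density is $f_k=\e^{-2}F(\xi/\e,ky_1)$. As $k\to\infty$, we have $\e\to0$ while $F$ stays bounded in $\mathcal X$. Hence $f_k\wk m\,\cH^{N-2}\llcorner(\{0\}\times\T^{N-2})$.
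\end{proof}

\end{document}
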